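\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmdiff}{Theorem \ref{theorem:difference}}
\newtheorem*{thmbasis}{Theorem \ref{theorem:basis}}
\newtheorem*{thmcluster}{Theorem \ref{theorem:cluster}}
\newtheorem*{thmcounter}{Theorem \ref{theorem:counterexample}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bm}{\mathbf m}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\tW}{\widetilde W}
\newcommand{\MM}{\mathfrak M}
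\newcommand{\LL}{\mathfrak L}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\ddim}{\mathbf{dim}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Crit}{Crit}

\title[Generic variables for quivers with potential]{Generic variables for quivers with potential and bases in Caldero-Chapoton algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be any finite quiver and $W$ a convergent potential on $Q$. We weight the Euler characteristics in the Caldero-Chapoton map by the Behrend function and prove that, with principal coefficients, the generic values of this map form a basis of the algebra spanned by all its values. The Jacobian algebra may be infinite dimensional, and no reddening sequence is needed. The weights are trivial when $W=0$ and do not change the cluster monomials. For a non-degenerate potential, the algebra lies between the cluster algebra and the upper cluster algebra. This extends Dupont's basis theorem from affine quivers to all quivers.

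We also show that the weights cannot be omitted: the unweighted statement, conjectured by Cerulli Irelli, Labardini-Fragoso and Schr\"oer, is false.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A central problem about cluster algebras is to construct bases containing the cluster monomials. For an acyclic quiver, Dupont \cite{Dupont} proposed the generic values of the Caldero-Chapoton map, which he called \emph{generic variables}. He proved that they form a $\Z$-basis of the cluster algebra in affine type $\tilde{\mathbb A}$. His main tool was the \emph{difference property}: for the minimal imaginary root, a special value of the map differs from the generic one by the value at a smaller module.

The other affine types were treated in \cite{DXX}. Geiss, Leclerc and Schr\"oer \cite{GLS} then settled all acyclic quivers, as a case of their theorem on unipotent cells. Plamondon \cite{Plamondon} described generic variables by general projective presentations over a finite dimensional Jacobian algebra. Qin \cite{Qin} proved that they form a basis of the upper cluster algebra when the quiver has a reddening sequence and the extended exchange matrix has full rank. The rank condition was removed for surfaces with at least two marked points on the boundary in \cite{GLFS}, and Fei \cite{Fei26} has recently obtained related bases from ramified quivers with potential. All these results concern quivers with a reddening sequence and finite dimensional Jacobian algebras. Both conditions are restrictive; see \cite{CT} for obstructions to the second.

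In general, generic variables need not belong to the cluster algebra \cite{Plamondon}. Cerulli Irelli, Labardini-Fragoso and Schr\"oer therefore introduced the \emph{Caldero-Chapoton algebra}, spanned by all values of the Caldero-Chapoton map. They conjectured that the generic variables are a basis of it, without any finiteness assumption \cite[Conjecture 1.1]{CLS}.

We disprove this conjecture, and we prove a corrected form of it for every quiver with a convergent potential. The correction comes from Donaldson-Thomas theory: each point of a quiver Grassmannian is counted with a sign times the Behrend function \cite{Behrend} of the variety of modules. Such weights have been used in cluster theory by Nagao \cite{Nagao}, Efimov \cite{Efimov}, and Hua and Keller \cite{HK}. They are all equal to $1$ when the potential vanishes, so they do not appear in Dupont's setting.

The proof establishes a difference property for all modules. We encode a presentation of a module as a potential on a quiver with one more vertex. The Caldero-Chapoton function then counts critical points. After a perturbation, the critical points that stay nilpotent give the generic variable, and those that move away give the functions of smaller modules. The encoding is in the spirit of Nakajima's Fourier transform \cite{Nakajima} and of the framed quivers of C\'ordova and Neitzke \cite{CN}. We also use the local quivers of Le Bruyn and Procesi \cite{LP}, with potentials as in \cite{Toda}, and Iomdin's device of adding a high power of a function \cite{Iomdin}.

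Section \ref{section:background} fixes the notation and states the results. Section \ref{section:framed} introduces framed potentials, and section \ref{section:generic} proves the difference property and the basis theorem. In section \ref{section:cluster} we compare our algebra with the cluster algebra. Section \ref{section:examples} contains examples, including the counterexample, and section \ref{section:questions} lists some questions.

\section{Background and main results}\label{section:background}

We work over $\C$, and $\int$ denotes integration with respect to the Euler characteristic.

\subsection{Quivers with potential}
Let $Q$ be a finite quiver with vertices $1,\dots,n$. Loops and $2$-cycles are allowed, and paths are composed from left to right. Vectors are compared coordinatewise, and $|\bd|=\sum d_i$. We set
$$\chi_Q(\bd,\be)=\sum_i d_ie_i-\sum_{i\to j}d_ie_j,\qquad \bd^\flat=\chi_Q(\bd,-)-\chi_Q(-,\bd),$$
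and regard the linear form $\bd^\flat$ as an element of $\Z^n$.

A \emph{potential} is a series $W=\sum w_\gamma\gamma$ of cycles of length at least $2$. Throughout, $W$ is \emph{convergent}, which means that $|w_\gamma|$ grows at most exponentially with the length of $\gamma$. Finite potentials are convergent, and every quiver without loops and $2$-cycles has a convergent potential which is non-degenerate in the sense of \cite{DWZ1}, see \cite{HK}.

Call a representation \emph{small} if, in suitable bases, its matrices lie in an open polydisc around $0$ on which the series $\tr W$ converges absolutely. Then $\tr W$ is an invariant holomorphic function on the open set of small points of $\rep(Q,\be)$. This set contains the preimage of a neighbourhood of $0$ in the affine quotient, and in particular all nilpotent representations.

Let $A$ be the completed Jacobian algebra of $(Q,W)$, and let $\mathfrak r$ be its arrow ideal. We write $S_i$ and $P_i$ for the simple and projective modules at $i$. The finite dimensional $A$-modules are the nilpotent critical points of $\tr W$.

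A \emph{presentation} is a map $f:P'\to P$ between finite direct sums of the $P_i$. Its \emph{weight} is $[P]-[P']\in\Z^n$. A \emph{decorated module} is a pair $(G,\bm)$, where $G$ is finite dimensional and is the cokernel of a presentation of weight $\bm$. Changing $f$ modulo $\mathfrak r^r$, for $r>\dim G$, does not change $G$. Decorated modules are equivalent to the decorated representations of \cite{DWZ1}, the decoration recording the summands $P_i\to0$ of $f$.

\subsection{Milnor fibres}
For a holomorphic function $h$ on a complex manifold $Y$ and $p\in Y$, set
$$\mathrm{MF}_{h,p}=\{p':\|p'-p\|<\varepsilon,\ h(p')=h(p)+t\},\qquad \phi_h(p)=1-\chi(\mathrm{MF}_{h,p}),$$
where $0<|t|\ll\varepsilon\ll1$. The function $\phi_h$ is constructible and vanishes outside the critical locus $\Crit h$. On $\Crit h$ it is $(-1)^{\dim Y}$ times the Behrend function. We use the following standard facts; see \cite{Schurmann} for the first three and \cite{Parusinski,Behrend} for the last.
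\begin{itemize}
\item[(M1)] The function $\phi$ commutes with pull-back by submersions and is multiplicative for sums of functions in disjoint sets of variables. Its value at the origin for a quadratic form of rank $r\geq0$ is $(-1)^r$.
\item[(M2)] For a constructible function $\alpha$, put $\Psi_h\alpha(p)=\int_{\mathrm{MF}_{h,p}}\alpha$ on $h^{-1}(0)$. Then $\Psi_h$ commutes with proper direct images.
\item[(M3)] The set $h^{-1}(0)$ has a \emph{good stratification}, that is, a Whitney stratification such that every limit of multiples of $dh$ at a point of a stratum vanishes on the tangent space of that stratum. If a submanifold $Y'$ is transverse to the strata, then $\phi_{h|_{Y'}}=\phi_h$ on $Y'\cap h^{-1}(0)$.
\item[(M4)] If $\Crit h$ is compact, then $(-1)^{\dim Y}\int_Y\phi_h$ is the index of the form $dh$. Hence $\int_Y\phi_h$ is constant along a path of holomorphic functions whose critical points stay in a compact set.
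\end{itemize}

\subsection{The Caldero-Chapoton map}
For a module $F$ of dimension vector $\be$, let $\nu(F)$ be the value at $F$ of the function $\phi_{\tr W}$ on $\rep(Q,\be)$. Let $\Gr^\be(G)$ be the variety of quotients of $G$ of dimension vector $\be$. Take indeterminates $x_i,y_i$ and put $\hat y^\be=y^\be x^{\be^\flat}$.

\begin{defi}
The \emph{weighted Caldero-Chapoton map} is given by
$$X_{G,\bm}=x^{-\bm}F_G(\hat y),\qquad\text{where } F_G(y)=\sum_\be y^\be\int_{\Gr^\be(G)}\nu .$$
We denote by $\CC(Q,W)$ the $\Z[y^{\pm1}]$-span of the $X_{G,\bm}$.
\end{defi}

Replacing $\nu$ by $1$ gives the usual functions, which we write $F^\chi_G$ and $X^\chi_{G,\bm}$. Up to vector space duality, they are those of \cite{DWZ2}, and of \cite{CLS} when $y=1$. If $W=0$, then $\nu=1$ and the two maps agree.

\begin{lem}\label{lem:product}
We have $X_{G,\bm}X_{G',\bm'}=X_{G\oplus G',\bm+\bm'}$. In particular $\CC(Q,W)$ is an algebra.
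\end{lem}
\begin{proof}
The circle which rescales $F'$ acts on the Milnor fibre at $F\oplus F'$. Its fixed locus is the Milnor fibre inside the space of block diagonal representations. So $\nu(F\oplus F')=\nu(F)\nu(F')$ by (M1), as in \cite{JS}. The group $\C^*$ which rescales $G'$ acts on $\Gr^\be(G\oplus G')$ and preserves $\nu$. Its fixed points are the direct sums of a quotient of $G$ and a quotient of $G'$, and the integral may be computed on them.
\end{proof}

Let $\Lambda\subset\Z^n$ be the set of weights of decorated modules. It is all of $\Z^n$ exactly when $A$ is finite dimensional \cite{CLS}. Fix a decorated module $(G,\bm)$, presented by $P'\to P$, and $r>\dim G$. A presentation $P'\to P$ which is general modulo $\mathfrak r^r$ has a cokernel of dimension vector at most $\ddim G$, by semicontinuity. The function $\nu$ is algebraically constructible on the projective varieties $\Gr^\be(P/P\mathfrak r^r)$, by Chow's theorem. Hence the dimension vector and the polynomial $F$ of this cokernel have general values
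$$\bd(\bm)\quad\text{and}\quad F_\bm .$$
They depend only on $\bm$, since a general presentation is invertible on a common summand of $P$ and $P'$, which can then be cancelled.

\begin{defi}
The \emph{generic variable} of weight $\bm\in\Lambda$ is $X_\bm=x^{-\bm}F_\bm(\hat y)$.
\end{defi}

The unweighted variables $X^\chi_\bm$ are defined in the same way. They are the generic Caldero-Chapoton functions of \cite{Plamondon,CLS}. For acyclic $Q$ and $y=1$, they are the generic variables of \cite{Dupont}.

\subsection{Main results}
The first result is the general difference property.

\begin{thmdiff}
For every decorated module $(G,\bm)$ there are integers $n_\bb$ such that
$$X_{G,\bm}=X_\bm+\sum_\bb n_\bb\,y^\bb X_{\bm-\bb^\flat},$$
where $\bb$ runs over the non-zero vectors of $\N^n$ with $\bm-\bb^\flat\in\Lambda$ and $\bb+\bd(\bm-\bb^\flat)\leq\ddim G$.
\end{thmdiff}

A choice of \emph{geometric coefficients} replaces the $y_i$ by Laurent monomials in new variables $z$, and the ground ring by $\Z[z^{\pm1}]$.

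\begin{thmbasis}
For every finite quiver $Q$ and every convergent potential $W$, the generic variables $X_\bm$, $\bm\in\Lambda$, form a $\Z[y^{\pm1}]$-basis of $\CC(Q,W)$. For any geometric coefficients they span the specialized algebra, and they are a basis of it if $\hat y^\be\neq1$ for all non-zero $\be\in\N^n$.
\end{thmbasis}

If $Q$ has no loops and no $2$-cycles, let $\mathcal A(Q)$ and $\mathcal U(Q)$ be the cluster algebra and the upper cluster algebra over $\Z[y^{\pm1}]$ with initial exchange relations $x_kx_k'=\prod_{k\to j}x_j+y_k\prod_{j\to k}x_j$.

\begin{thmcluster}
If $W$ is non-degenerate, then every cluster monomial is a generic variable and $\mathcal A(Q)\subset\CC(Q,W)\subset\mathcal U(Q)$. If moreover $Q$ has a reddening sequence, then $\CC(Q,W)=\mathcal U(Q)$.
\end{thmcluster}

We recover from this the theorems of \cite{Dupont,GLS} on acyclic quivers (corollary \ref{corol:acyclic}). Finally, the weights are necessary.

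\begin{thmcounter}
There is a quiver with three vertices and a finite non-degenerate potential for which some $X^\chi_{M,\bm}$ is not in the $\Z[y^{\pm1}]$-span of the unweighted generic variables. After adding one vertex and one arrow, the same holds for $y=1$ and the $\C$-span. Thus \cite[Conjecture 1.1]{CLS} is false.
\end{thmcounter}

\section{Framed quivers and framed potentials}\label{section:framed}

\subsection{The series of a framed potential}
A \emph{framed quiver} $\tQ$ is obtained from $Q$ by adding a vertex $\infty$, finitely many arrows $\iota:\infty\to i$ and $\rho:j\to\infty$, and loops $\lambda_1,\dots,\lambda_l$ at $\infty$. Its \emph{weight} $\bm$ is given by $m_i=\#\{\infty\to i\}-\#\{i\to\infty\}$.

A \emph{framed potential} is a convergent series $\tW$ of cycles of $\tQ$ whose terms avoiding $\infty$ add up to $W$. Linear terms in the $\lambda_i$ are allowed. We write
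$$\tW=W+q(\lambda)+\sum_{\iota,\rho}\iota f_{\iota\rho}\rho+R,$$
where the $f_{\iota\rho}$ are series of paths of $Q$, and each cycle of $R$ contains an arrow $\rho$ and visits $\infty$ at least twice. The matrix $f=(f_{\iota\rho})$ defines a presentation of weight $\bm$. We put $G(\tW)=\coker f$.

Let $\MM_\be$ be the moduli space of representations of $\tQ$ which have dimension vector $\be$ on $Q$, dimension $1$ at $\infty$, and are generated by the space at $\infty$. It is smooth, and projective over the affine quotient \cite{King}. The functions on that quotient are generated by traces of cycles \cite{LP}. So the nilpotent representations form a projective subvariety $\LL_\be\subset\MM_\be$.

Forgetting $\lambda$ and $\rho$ maps $\MM_\be$ to the smooth variety $H_\be$ of representations $F$ of $Q$ with generators indexed by the arrows $\iota$. Let $\mathcal V_\be$ be the vector bundle on $H_\be$ with fibre $\bigoplus_{\rho:j\to\infty}F_j$. Then $\MM_\be=\C^l\times\mathcal V_\be^*$, and $\LL_\be$ is the locus where $\lambda=0$, $\rho=0$ and $F$ is nilpotent. Applying $f$ to the generators gives a section $s_f$ of $\mathcal V_\be$ near the nilpotent locus. Near $\LL_\be$ we have
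\begin{equation}\label{eq:h}
h:=\tr\tW=\tr W+q(\lambda)+\langle\rho,s_f\rangle+\tr R .
\end{equation}
Locally $\tr R=\langle\rho,s'\rangle$, where $s'$ vanishes for $\lambda=0$, $\rho=0$. Therefore
\begin{equation}\label{eq:crit}
\Crit h\cap\LL_\be=\Gr^\be(G(\tW))\ \text{ if } dq(0)=0,\qquad \Crit h\cap\LL_\be=\emptyset\ \text{ otherwise.}
\end{equation}
We set
$$Z(\tW)=\sum_\be y^\be\int_{\LL_\be}\phi_h .$$
If $G(\tW)$ is finite dimensional, only the terms with $\be\leq\ddim G(\tW)$ can be non-zero.

\begin{lem}\label{lem:FisZ}
For every decorated module $(G,\bm)$, there is a framed potential $\tW$ of weight $\bm$ with $G(\tW)=G$ and $Z(\tW)=F_G$.
\end{lem}
\begin{proof}
Present $G$ by a matrix $f$ of weight $\bm$ whose entries are finite combinations of paths, and introduce the corresponding arrows $\iota$ and $\rho$. Add a loop $\lambda_\gamma$ for each cycle $\gamma=\iota p\rho$, where $p$ is a path of $Q$ of length at most $\dim G$. Put
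$$\tW=W+\sum\iota f_{\iota\rho}\rho+\sum_\gamma\lambda_\gamma\gamma .$$
Then $h=\tr W+\langle\rho,s_f+s_\lambda\rangle$, where $s_\lambda$ is linear in $\lambda$. For $\be\leq\ddim G$, the map $\lambda\mapsto s_\lambda$ is onto each fibre of $\mathcal V_\be$. So local coordinates on $H_\be$, together with the components of $\rho$ and of $s_f+s_\lambda$, are part of a coordinate system on $\MM_\be$. In it, $h$ is the sum of $\tr W$ and a quadratic form of even rank in other variables. By (M1), $\phi_h=\nu$ on $\Gr^\be(G)$.
\end{proof}

\begin{lem}\label{lem:nilpotent}
Assume that $G=G(\tW)$ is finite dimensional. In a neighbourhood of the nilpotent locus of $H_\be$, every point with $d\tr W=0$ and $s_f=0$ is nilpotent.
\end{lem}
\begin{proof}
By curve selection, it suffices to consider a holomorphic arc $F(t)$ of such points with $F(0)$ nilpotent. Its reduction modulo $t^j$ is a finite dimensional nilpotent representation satisfying the Jacobian relations. It is generated over $\C[t]$ by a homomorphic image of $G$, so the paths of length $\dim G$ act on it by zero. Since this holds for all $j$, these paths vanish on every $F(t)$.
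\end{proof}

\subsection{Localization at a core}
The \emph{core} of a point of $\MM_\be$ is its quotient by the largest nilpotent subrepresentation vanishing at $\infty$. It is a point of some $\MM_\bb$ with $\bb\leq\be$, and it has no subrepresentation $S_i$. A point and its core have the same traces along all cycles. The cores with $\bb=0$ are the points of $\MM_0=\C^l$.

\begin{lem}\label{lem:local}
Let $\tW$ be a framed potential of weight $\bm$ and let $C\in\MM_\bb$ be a small core. There is a framed potential $\tW_C$, on a framed quiver $\tQ'$ of weight $\bm-\bb^\flat$, with the following property. For each $\be\geq\bb$, there is a local isomorphism $\Phi$ from a neighbourhood of $\LL'_{\be-\bb}$ in $\MM'_{\be-\bb}$ to $\MM_\be$ such that
\begin{enumerate}
\item $\Phi$ maps $\LL'_{\be-\bb}$ bijectively onto the set of points with core $C$;
\item $h\circ\Phi=\tr\tW_C+h(C)$.
\end{enumerate}
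If $\bb=0$, then $\tW_C$ is obtained from $\tW$ by translating the loops.
\end{lem}
\begin{proof}
Put $E_\infty=C$ and $E_i=S_i$. As $C$ is generated by one vector at $\infty$ and is a core, we have $\End(E_a)=\C$ and $\Hom(E_a,E_b)=0$ for $a\neq b$. Let the arrows $a\to b$ of $\tQ'$ be cocycles representing a basis of $\Ext^1_{\tQ}(E_a,E_b)$. Between vertices of $Q$ we take the arrows of $Q$. Then $\tQ'$ is a framed quiver, and its weight at $i$ is
$$\dim\Ext^1(C,S_i)-\dim\Ext^1(S_i,C)=\chi_{\tQ}(S_i,C)-\chi_{\tQ}(C,S_i)=(\bm-\bb^\flat)_i .$$

For a representation $V$ of $\tQ'$, let $\Phi V$ be the direct sum $\bigoplus_aV_a\otimes E_a$, with $\sum_\xi V_\xi\otimes\xi$ added to its structure maps, where $\xi$ runs over the arrows of $\tQ'$. The functor $\Phi$ is exact, and it is bijective on $\Hom$ and $\Ext^1$ between the nilpotent simples. Both categories are hereditary, so by the five lemma it is bijective on $\Hom$ and $\Ext^1$ between all nilpotent representations. It therefore identifies these with the representations filtered by the $E_a$.

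Let $V$ be nilpotent, of dimension $1$ at $\infty$. It is generated at $\infty$ if and only if it has no quotient $S_i$. This holds if and only if $\Phi V$ has no quotient $S_i$, that is, if and only if $\Phi V$ is generated at $\infty$ and has core $C$. This proves (1). The differential of $\Phi$ at such a point is the bijection $\Ext^1(V,V)\to\Ext^1(\Phi V,\Phi V)$, so $\Phi$ is a local isomorphism.

Finally, expand $\tr\tW(\Phi V)$ in traces of cycles of $\tQ'$ and drop the constant term. This defines $\tW_C$ and gives (2). The expansion converges absolutely when the $V_\xi$ are close to $0$, because $C$ is small. Hence $\tW_C$ is convergent. Its terms avoiding $\infty$ involve only the blocks $V_i\otimes S_i$, so they add up to $W$.
\end{proof}

\section{Generic variables}\label{section:generic}

\subsection{Isolating the critical locus}
The critical locus of \eqref{eq:h} need not be compact, so (M4) cannot be applied directly. We remedy this with a form of Iomdin's formula \cite{Iomdin}. For algebraic functions, a motivic version is proved in \cite{GLM}. We include a proof of the statement we need.

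\begin{lem}\label{lem:iomdin}
Let $h,g$ be holomorphic functions near a compact analytic subset $K$ of a manifold, both vanishing on $K$. For all large $k$:
\begin{enumerate}
\item $\phi_h=2\phi_{h+g^k}-\phi_{h+g^{2k}}$ on $K$;
\item $\Crit(h+g^k)=\Crit h\cap\{g=0\}$ in a neighbourhood of $K$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) we show that, for large $k$, the difference $\Psi_{h+g^k}1-\Psi_h1$ is $k$ times a fixed function on $K$. By resolution of singularities and induction on dimension, the function $1$ is, near $K$, an integral combination of proper direct images of constant functions on manifolds where each of $h,g$ is zero or locally a monomial times a unit. By (M2), we may work at a point of such a manifold above $K$. By compactness, only finitely many exponents occur.

The claim is clear if $g=0$. If $h=0$, it follows from $\chi(\mathrm{MF}_{g^k})=k\chi(\mathrm{MF}_g)$. Otherwise $h$ and $g$ are $t^a$ and $t^b$ up to units, in local coordinates $t$, with $a,b\neq0$. If the support of $a$ is contained in that of $b$, then $h+g^k$ is $h$ times a unit for large $k$, and the difference is zero.

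In the remaining case $a$ and $b$ are linearly independent, so a change of coordinates removes both units. For large $k$, the polynomial $t^a+t^{kb}$ is quasi-homogeneous with positive weights, so we may use $\{t^a+t^{kb}=1\}$ as its Milnor fibre. Cut this set along the coordinate tori. A torus on which only one monomial is non-zero contributes to $\chi$ only if it has dimension one. These tori give $\chi(\mathrm{MF}_h)$ for $t^a$, and $k\chi(\mathrm{MF}_g)$ for $t^{kb}$. A torus on which both monomials are non-zero contributes only if it has dimension two, and then it gives $-k|\det(a,b)|$. This proves (1).

On $\{g=0\}$ we have $d(h+g^k)=dh$. So if (2) fails, there is an arc of critical points of $h+g^k$ starting in $K$, on which $g$ is not identically zero. Along it $h=-g^k$. Lift the arc to an embedded resolution of $\{hg=0\}$, and let $a,b$ be the exponents at its origin. If they were independent, $dh\wedge dg$ would not vanish outside the divisor near this point, whereas it vanishes along the arc. So they are proportional, and $a=kb$. This is impossible for large $k$.
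\end{proof}

\subsection{Transverse potentials}
Fix good stratifications for the functions $\tr W$ near the nilpotent loci of the $H_\be$. Call $\tW$ \emph{transverse} if $G(\tW)$ is finite dimensional, $0$ is a non-degenerate critical point of $q$, and the restriction of $s_f$ to every stratum is transverse to the zero section for all $\be\leq\ddim G(\tW)$.

\begin{lem}\label{lem:transverse}
If $\tW$ is transverse, then $Z(\tW)=(-1)^lF_{G(\tW)}$.
\end{lem}
\begin{proof}
Fix $\be\leq\ddim G(\tW)$. For $\kappa\in[0,1]$, let $h_\kappa$ be the function \eqref{eq:h} with $R$ replaced by $\kappa R$. We claim that, in a neighbourhood of $\LL_\be$ independent of $\kappa$, all critical points of $h_\kappa$ lie in $\LL_\be$.

Suppose that critical points $(F_j,\lambda_j,\rho_j)$ of $h_{\kappa_j}$, with $\rho_j\neq0$, converge to a point $F\in\LL_\be$. Then $s_f(F)=0$ by \eqref{eq:crit}. Trivialize $\mathcal V_\be$ near $F$, and assume that $\rho_j/\|\rho_j\|$ tends to $\bar\rho$. Differentiating \eqref{eq:h} along $H_\be$ gives
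$$\|\rho_j\|^{-1}\,d\tr W(F_j)\longrightarrow-\langle\bar\rho,ds_f(F)\rangle .$$
By (M3), the limit vanishes on the tangent space of the stratum of $F$. This contradicts transversality. Hence $\rho=0$ at all critical points near $\LL_\be$. At such a point $dq(\lambda)=0$, so $\lambda=0$, and then $s_f=0$ and $d\tr W=0$. The claim follows from lemma \ref{lem:nilpotent}.

By (M4) we may now assume that $R=0$. Near a point of $\Gr^\be(G(\tW))$, the components of $s_f$ are part of a coordinate system on $H_\be$, and they cut out a submanifold $Y$. In these coordinates write $\tr W=\tr W|_Y+\langle w,s_f\rangle$. Then
$$h=\tr W|_Y+q(\lambda)+\langle\rho+w,s_f\rangle .$$
By (M1) and (M3), at the given point $\phi_h=(-1)^l\phi_{\tr W|_Y}=(-1)^l\nu$.
\end{proof}

\subsection{The difference property}
For $\bm\in\Z^n$ and $\bd\in\N^n$, let $\mathcal S(\bm,\bd)$ be the $\Z$-span of the polynomials
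$$y^\bb F_{\bm-\bb^\flat},\qquad \bb\in\N^n,\quad \bm-\bb^\flat\in\Lambda,\quad \bb+\bd(\bm-\bb^\flat)\leq\bd .$$
Note that $y^\bb\mathcal S(\bm-\bb^\flat,\bd')\subset\mathcal S(\bm,\bd)$ whenever $\bb+\bd'\leq\bd$.

\begin{prop}\label{prop:main}
Let $\tW$ be a framed potential of weight $\bm$ such that $G(\tW)$ has finite dimension vector $\bd$. Then $Z(\tW)\in\mathcal S(\bm,\bd)$.
\end{prop}
\begin{proof}
We use induction on $|\bd|$, for all framed quivers at once. Put $\bc=\bd+(1,\dots,1)$. Let $\Gamma$ consist of the loops at $\infty$ and of the cycles $\iota p\rho$, where $p$ is a path of $Q$ of length at most $|\bc|$. For $\be\leq\bc$, the common zero set of the functions $\tr\gamma$, $\gamma\in\Gamma$, on $\MM_\be$ is $\{\lambda=0,\rho=0\}$.

\emph{Step 1: isolating the nilpotent critical points.}
Let $\gamma\in\Gamma$. We have $\tr\gamma^k=(\tr\gamma)^k$, since the dimension at $\infty$ is $1$. For large $k$, lemma \ref{lem:iomdin} gives
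$$Z(\tW)=2Z(\tW+\gamma^k)-Z(\tW+\gamma^{2k}).$$
The two new potentials have the same matrix $f$. Near $\LL_\be$, for $\be\leq\bc$, their critical locus is $\Crit h\cap\{\tr\gamma=0\}$. Repeat this for each element of $\Gamma$ in turn. By lemma \ref{lem:nilpotent}, we are reduced to the case where, for every $\be\leq\bc$, all critical points of $h$ near $\LL_\be$ lie in $\LL_\be$.

\emph{Step 2: perturbing the potential.}
The traces of a fixed finite set of cycles define proper maps $\pi_\be:\MM_\be\to\C^N$ with $\pi_\be^{-1}(0)=\LL_\be$, for all $\be\leq\bc$. Choose a ball $U$ around $0$ such that, above its closure, all representations are small and all critical points of $h$ are nilpotent. For $u\in\C^\Gamma$, put
$$\tW^u=\tW+\sum_{\gamma\in\Gamma}u_\gamma\gamma,\qquad h_u=\tr\tW^u .$$
By properness, for $u$ close to $0$ the critical points of $h_u$ above $U$ lie above $\frac12U$. By \eqref{eq:crit}, for such $u$ we also have:
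\begin{equation}\label{eq:empty}
h_u\text{ has no critical point in }\pi_\be^{-1}(U)\text{ if }\be\leq\bc\text{ and }\be\not\leq\bd .
\end{equation}
Now (M4) gives
$$Z(\tW)=\sum_{\be\leq\bc}y^\be\int_{\pi_\be^{-1}(U)}\phi_{h_u}.$$
The critical loci here are compact analytic sets, hence projective varieties, and taking the core is a constructible map on them. We integrate first along its fibres, which are described by lemma \ref{lem:local}. By \eqref{eq:crit} applied to $\tW^u_C$, the fibre over a core $C\in\MM_\bb$ contains a critical point only if $C$ itself is critical.

Let $C$ be a critical core above $U$, and put $G_C=G(\tW^u_C)$. Every quotient $F$ of $G_C$ with $\bb+\ddim F\leq\bc$ gives a critical point above $U$. So it satisfies $\bb+\ddim F\leq\bd$, by \eqref{eq:empty}. Any finite dimensional quotient is reached from $0$ through quotients that grow by one simple module at a time. Hence all of them satisfy this bound, so $G_C$ is finite dimensional and
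\begin{equation}\label{eq:bound}
\bb+\ddim G_C\leq\bd .
\end{equation}
The fibres over $C$, for all $\be\leq\bc$, therefore contribute exactly $y^\bb Z(\tW^u_C)$. Thus $Z(\tW)$ is a finite integral combination of such polynomials. If $\bb\neq0$, then $y^\bb Z(\tW^u_C)\in\mathcal S(\bm,\bd)$ by \eqref{eq:bound} and the induction hypothesis.

\emph{Step 3: the cores with $\bb=0$.}
Write $u=(u',u'')$, where $u'$ consists of the coefficients of the loops. The remaining cores are the critical points of $q(\lambda)+\langle u',\lambda\rangle$ above $U$. By Sard's theorem, we can choose $u'$ so that they are non-degenerate, and so finite in number. They do not depend on $u''$.

For such a core $C$, the matrix of $\tW^u_C$ is $f_C+u''$. Here $f_C$ is independent of $u''$, and $u''$ is viewed as an arbitrary small matrix of combinations of paths of length at most $|\bc|$. The sections $s_{u''}$ generate $\mathcal V_\be$ for $\be\leq\bc$. By Sard's theorem again, for almost all $u''$ every $\tW^u_C$ is transverse. For almost all $u''$, every $f_C+u''$ is also general modulo $\mathfrak r^{|\bc|}$. Lemma \ref{lem:transverse} then gives $Z(\tW^u_C)=\pm F_\bm$, which lies in $\mathcal S(\bm,\bd)$.
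\end{proof}

\begin{theorem}\label{theorem:difference}
For every decorated module $(G,\bm)$ there are integers $n_\bb$ such that
$$X_{G,\bm}=X_\bm+\sum_\bb n_\bb\,y^\bb X_{\bm-\bb^\flat},$$
where $\bb$ runs over the non-zero vectors of $\N^n$ with $\bm-\bb^\flat\in\Lambda$ and $\bb+\bd(\bm-\bb^\flat)\leq\ddim G$.
\end{theorem}
\begin{proof}
By lemma \ref{lem:FisZ} and proposition \ref{prop:main}, $F_G\in\mathcal S(\bm,\ddim G)$. Comparing constant terms shows that the coefficient of $F_\bm$ is $1$. Substitute $\hat y$ for $y$ and multiply by $x^{-\bm}$.
\end{proof}

\subsection{The generic basis}

\begin{theorem}\label{theorem:basis}
For every finite quiver $Q$ and every convergent potential $W$, the generic variables $X_\bm$, $\bm\in\Lambda$, form a $\Z[y^{\pm1}]$-basis of $\CC(Q,W)$. For any geometric coefficients they span the specialized algebra, and they are a basis of it if $\hat y^\be\neq1$ for all non-zero $\be\in\N^n$.
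\end{theorem}
\begin{proof}
The sum in theorem \ref{theorem:difference} is finite, so the $X_\bm$ span, before and after specialization. For independence we use the usual leading term argument, as in \cite{CLS,GLFS}. Under the stated condition, Gordan's lemma gives a grading of the Laurent polynomials in $x$ and $z$ in which every $\hat y_i$ has positive degree. The part of lowest degree of $z^{\mathbf a}X_\bm$ is then $z^{\mathbf a}x^{-\bm}$, and these monomials are distinct. The condition holds for $z=y$.
\end{proof}

\section{Generic variables and cluster algebras}\label{section:cluster}

In this section, $Q$ has no loops and no $2$-cycles.

\subsection{The Laurent property}

\begin{lem}\label{lem:upper}
We have $\CC(Q,W)\subset\mathcal U(Q)$.
\end{lem}
\begin{proof}
With principal coefficients, $\mathcal U(Q)$ consists of the elements which are Laurent polynomials in the initial cluster and in the $n$ adjacent ones \cite[Corollary 1.9]{BFZ}. Fix $(G,\bm)$, a vertex $k$ and a line $D\subset\Z^n$ parallel to the $k$-th axis. The integer $\mu=(\bm-\be^\flat)_k$ is the same for all $\be\in D$. If $\mu>0$, we must show that $(1+y_k)^\mu$ divides the part of $F_G$ with exponents in $D$.

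Choose a presentation $f$ as in lemma \ref{lem:FisZ}. Only finitely many $H_\be$ with $\be\in D$ are non-empty. Let $V$ be the space of matrices of the same shape as $f$, with entries of length at most $r$, where $r$ is large. Then
$$I_\be=\{(f',F)\in V\times H_\be: s_{f'}(F)=0\}$$
is a vector bundle over $H_\be$. The projection to $V$ and the traces of cycles give proper maps $\pi_\be:I_\be\to V\times\C^N$. Near $(f,0)$, the functions $\tr W$ are pulled back from a single holomorphic function. By (M1) and (M2), the part of $F_G$ on $D$ is an integral combination of polynomials
$$\sum_{\be\in D}\chi\big(\pi_\be^{-1}(f',v)\big)\,y^\be .$$

These fibres consist of submodules $B$ of the cokernel $G'$ of $f'$ over the path algebra $\C Q$. Group them according to the largest submodule $B^+\supset B$ with $B^+/B\in\add S_k$. This does not change the traces on the quotient. Each group is a union of ordinary Grassmannians, and contributes a monomial times $(1+y_k)^{\dim\Hom(B^+,S_k)}$. The quotient $F=G'/B^+$ has no submodule $S_k$, so $\chi_Q(S_k,F)\leq0$. The long exact sequence gives
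\begin{align*}
\dim\Hom(B^+,S_k)&\geq\dim\Hom(G',S_k)-\dim\Ext^1(G',S_k)-\chi_Q(F,S_k)\\
&\geq m_k-\chi_Q(F,S_k)+\chi_Q(S_k,F)=\mu. \qedhere
\end{align*}
\end{proof}

\subsection{Cluster monomials}

\begin{lem}\label{lem:monomials}
If $W$ is non-degenerate, then every cluster monomial is a generic variable $X_\bm$.
\end{lem}
\begin{proof}
A cluster monomial has the form $X^\chi_{G,\bm}$, where $(G,\bm)$ has vanishing $E$-invariant \cite{DWZ2}. Its presentation has an open orbit, so $F_G=F_\bm$. We show that $F_G=F_G^\chi$ by following Nagao's computation \cite{Nagao}.

The mutation sequence gives torsion classes $0=\mathcal T_0,\dots,\mathcal T_r=\mathcal T$ of modules. Two consecutive classes differ by a category $\add E_j$, where $\End(E_j)=\C$, $\Ext^1_A(E_j,E_j)=0$, and $\ddim E_j$ is a $c$-vector up to sign. Moreover $G\in\mathcal T$, and $\dim\Hom(G,T)=\bm\cdot\ddim T$ for $T\in\mathcal T$. In the motivic Hall algebra, it follows that $1_{\mathcal T}$ is a product of the elements $1_{\add E_j}^{\pm1}$ and that
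$$\sum_\be[\Gr^\be(G)]=\sigma(1_{\mathcal T})*1_{\mathcal T}^{-1},$$
where $\sigma$ multiplies the part of degree $\be$ by $[\mathbb A^1]^{\bm\cdot\be}$. Integration against $1$ and integration against $\nu$ are both Poisson morphisms from the semiclassical Hall algebra to the same torus; see \cite{JS}, and \cite[Section 5]{HK} for convergent potentials. (The sign $(-1)^{\chi_Q(\be,\be)}$ between $\nu$ and the Behrend function of the stack removes the usual sign twist.) The image of the right-hand side is determined by the images of the classes $[E_j]$. So it suffices to check that $\nu(E_j)=1$.

Near $E_j$, the critical scheme of $\tr W$ is the orbit of $E_j$, which has codimension $1-\chi_Q(E_j,E_j)$. By (M1), we need $\chi_Q(\bc,\bc)$ to be odd for every $c$-vector $\bc$. This is true initially. A mutation replaces $\bc$ by $\pm\bc$ or by $\bc+a\bc'$, where $\bc'$ is a $c$-vector and $a=\pm\bc^\flat(\bc')$. Modulo $2$, the value of the quadratic form at $\bc+a\bc'$ is $1+a^2+a^2=1$.
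\end{proof}

\begin{theorem}\label{theorem:cluster}
If $W$ is non-degenerate, then every cluster monomial is a generic variable and $\mathcal A(Q)\subset\CC(Q,W)\subset\mathcal U(Q)$. If moreover $Q$ has a reddening sequence, then $\CC(Q,W)=\mathcal U(Q)$.
\end{theorem}
\begin{proof}
The first sentence follows from lemmas \ref{lem:product}, \ref{lem:upper} and \ref{lem:monomials}. If $Q$ has a reddening sequence, then $\Lambda=\Z^n$, the $X^\chi_\bm$ are a basis of $\mathcal U(Q)$, and the vectors $\bm-\bd(\bm)^\flat$ are pairwise distinct \cite{Qin}. By homogeneity and comparison of lowest terms, we get a finite sum
$$F_\bm=F^\chi_\bm+\sum_{\bb\in\N^n\setminus0}n_\bb\, y^\bb F^\chi_{\bm-\bb^\flat}.$$
The highest terms of the summands are distinct, so $n_\bb\neq0$ implies $|\bb|+|\bd(\bm-\bb^\flat)|\leq|\bd(\bm)|$. By induction on $|\bd(\bm)|$, every $X^\chi_\bm$ lies in $\CC(Q,W)$.
\end{proof}

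\section{Examples of generic bases and a counterexample}\label{section:examples}

\subsection{The zero potential}
For $W=0$ there are no weights. Theorem \ref{theorem:basis} then says that the usual generic variables form a basis of the Caldero-Chapoton algebra, with principal coefficients, of the completed path algebra of any quiver. For acyclic quivers we recover the theorems of Dupont and of Geiss, Leclerc and Schr\"oer.

\begin{corol}[\cite{Dupont,GLS}]\label{corol:acyclic}
If $Q$ is acyclic, the generic variables at $y=1$ form a $\Z$-basis of the coefficient-free cluster algebra.
\end{corol}
\begin{proof}
By \cite{BFZ}, $\mathcal A(Q)=\mathcal U(Q)$, and the standard monomials are a basis both of $\mathcal A(Q)$ and of the coefficient-free cluster algebra. Hence every $\Z[y^{\pm1}]$-basis of $\mathcal A(Q)$ specializes to a basis. Apply theorems \ref{theorem:basis} and \ref{theorem:cluster}.
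\end{proof}

\subsection{One loop}
Let $Q$ be a loop $\alpha$ and $W=\alpha^3$, so that $A=\C[\alpha]/(\alpha^2)$. Then $\nu(S)=-2$ and $\nu(A)=1$. Thus $F_A=(1-y)^2$, whereas $F^\chi_A=1+y+y^2$. The generic variable of weight $1$ vanishes at $y=1$. So some condition on the coefficients is needed for independence in theorem \ref{theorem:basis}.

\subsection{The unweighted conjecture}
Let $Q$ have vertex set $\Z/3\Z$ and arrows $\alpha_i,\beta_i,\gamma_i:i\to i+1$. Write $\alpha=\sum\alpha_i$, and similarly for $\beta$ and $\gamma$. Set
$$W=\alpha\beta\gamma-\alpha\gamma\beta+\alpha^6+\gamma^9 .$$
The Jacobian relations are
\begin{equation}\label{eq:relations}
\gamma\beta=\beta\gamma+6\alpha^5,\qquad \gamma\alpha=\alpha\gamma,\qquad \beta\alpha=\alpha\beta+9\gamma^8 .
\end{equation}
The cubic part of $W$ is the potential of the local projective plane, which is non-degenerate \cite{TV}. Every quiver in the mutation class is an oriented triangle. For such quivers, the terms of degree at least $6$ affect neither the quadratic part of a premutation nor the cubic part of its reduction. Hence $W$ is non-degenerate too.

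\begin{theorem}\label{theorem:counterexample}
For this quiver with potential, some $X^\chi_{M,\bm}$ is not in the $\Z[y^{\pm1}]$-span of the unweighted generic variables. After adding one vertex and one arrow, the same holds for $y=1$ and the $\C$-span. Thus \cite[Conjecture 1.1]{CLS} is false.
\end{theorem}
\begin{proof}
Take $\bm=(1,-2,0)$, and let $M$ be the cokernel of $(\alpha_0,\beta_0):P_1^2\to P_0$. Its generator $v$ satisfies $v\alpha=v\beta=0$. By induction, the first two relations show that $\alpha$ and $\beta$ kill every $v\gamma^k$. The third gives $v\gamma^8=0$. Conversely, the uniserial representation of length $8$ with $\alpha=\beta=0$ satisfies \eqref{eq:relations}. So $M$ is uniserial of length $8$.

In the same way, the cokernel of $(\beta_0,\gamma_0)$ has length $5$. So a general cokernel $G$ of weight $\bm$ has length at most $5$. By \eqref{eq:relations}, $P_0/P_0\mathfrak r^5$ is the commutative ring $\C[\alpha,\beta,\gamma]/(\alpha,\beta,\gamma)^5$. Its quotient by two elements with independent linear parts is isomorphic to $\C[s]/(s^5)$. Hence $G$ is uniserial of length $5$.

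Put $t=y_0y_1y_2$ and $L=1+y_0+y_0y_1$. A uniserial module has one quotient of each length, so
\begin{equation}\label{eq:ratio}
F^\chi_\bm=(1+t)L,\qquad F^\chi_M=(1+t+t^2)L .
\end{equation}
As $(1,1,1)^\flat=0$, this gives $(1+t)X^\chi_{M,\bm}=(1+t+t^2)X^\chi_\bm$. The unweighted generic variables are independent over $\Z[y^{\pm1}]$, by the proof of theorem \ref{theorem:basis}. If $X^\chi_{M,\bm}$ were in their span, $1+t$ would divide $1+t+t^2$, which is false.

Now add a vertex $3$ and an arrow $3\to0$, keep $W$, extend $\bm$ by zero and set $y=1$. Then $\hat y_0\hat y_1\hat y_2=x_3$. The modules $P_0$ and $P_1$ are unchanged, and $\Hom(P_3,P_0)=0$. So for each $k\geq0$, the generic variable of weight $(1,-2,0,-k)$ is $x_3^kX^\chi_\bm$. The exchange matrix has determinant $9$, so there is a rational grading in which every $\hat y_i$ has degree $1$. In the corresponding completion, \eqref{eq:ratio} gives
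$$X^\chi_{M,\bm}=X^\chi_\bm+\sum_{k\geq2}(-1)^kx_3^kX^\chi_\bm .$$
Expansions in generic variables are unique in this completion, because their lowest terms are distinct monomials. Hence $X^\chi_{M,\bm}$ is not a finite combination of them.
\end{proof}

\section{Conjectures and questions}\label{section:questions}

The potential in theorem \ref{theorem:counterexample} is non-degenerate, but it is not a general potential on its quiver. Our results leave the following points open.

\begin{question}
Can the unweighted conjecture fail for a very general potential?
\end{question}

\begin{question}
For which non-degenerate $(Q,W)$ without a reddening sequence is $\CC(Q,W)$ the whole upper cluster algebra?
\end{question}

\end{document}
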